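\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.35cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\prox}{prox}

\title{Outrunning FISTA with Subquadratic Memory:\\ Sketching, Probing and Halving}
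\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
FISTA stores a few vectors and needs about $\eps^{-1/2}$ iterations to reach accuracy $\eps$. Cutting-plane schemes in dimension $n$ depend only logarithmically on $1/\eps$, but store about $n^2$ numbers. It is natural to expect that any scheme with substantially less than quadratic memory must pay a power of $1/\eps$, and for deterministic feasibility algorithms this is a theorem. We show that it is false for convex minimization. We construct a randomized first-order scheme that minimizes any Lipschitz convex function over the unit ball with $O(n^{3/2}\log^4(n/\eps))$ bits of memory and $n^{O(\log\log(1/\eps))}$ oracle calls, for $e^{-n}\le\eps\le1/4$. The same bounds hold for the composite problems solved by FISTA. The scheme never stores its preconditioner. It stores about $\sqrt n$ vectors, and recomputes the preconditioner by querying the oracle near the subspaces that they span.
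\end{abstract}

\section{Introduction}

First-order methods for convex optimization fall into two broad families. Inertial schemes go back to Nesterov \cite{Nes83} and were extended to non-smooth problems by Beck and Teboulle \cite{BT09} under the name FISTA. They carry a few vectors from one iteration to the next and converge at a polynomial rate. Cutting-plane schemes converge linearly on every convex problem, but carry a matrix. This paper asks whether the matrix is needed.

Our model problem is
\begin{equation}\label{eq:P}\tag{$\mathcal P$}
\min_{x\in\R^n}\ \Phi(x):=F(x)+R(x),
\end{equation}
under the usual assumptions:
\begin{enumerate}[label=(\textbf{H.\arabic*}),leftmargin=4em,itemsep=0pt]
\item $R$ is proper, convex and lower semi-continuous;
\item $F$ is convex and $\nabla F$ is $L$-Lipschitz;
\item $\Phi$ has a minimizer $x^\star$ with $\norm{x^\star}\le D$.
\end{enumerate}
We shall solve the more general problem of minimizing a Lipschitz convex function over a ball, and reduce \eqref{eq:P} to it.

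\subsection{First-order schemes and their memory}

\paragraph{FISTA and its variants}
These schemes iterate
\[
y_k=x_k+a_k(x_k-x_{k-1}),\qquad x_{k+1}=\prox_{\gamma_kR}\big(y_k-\gamma_k\nabla F(y_k)\big),
\]
and the parameters of \cite{BT09} give the error $O(LD^2/k^2)$. Restarting \cite{OC15}, and the lazy-start, adaptive and greedy rules of Liang, Luo and Sch\"onlieb \cite{LLS}, are often much faster in practice, although a restart may never be triggered \cite{BCLS26}. No choice of $a_k\in[0,1]$ and $\gamma_k\le2/L$ improves the worst case. Indeed, take $n=1$, $x_{-1}=x_0=0$, $F(x)=-cx$, and let $R$ be the indicator of $[0,D]$. Then $x_k\le ck(k+1)/L$, and $c=LD/(2k(k+1))$ gives an error of at least $LD^2/(4k(k+1))$.

The lower bound that makes $1/k^2$ optimal among \emph{all} methods needs $n\ge k$ \cite{NY83}. Yet FISTA is routinely run with $k\gg n$: the least squares example of \cite{LLS} has $n=201$ and $k=10^6$. Faster polynomial rates are also known for special constraint sets, through bundle methods that retain past gradients \cite{MBGM26}.\paragraph{Cutting-plane schemes}
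Vaidya's method \cite{Vai96} needs about $n\log(1/\eps)$ oracle calls and about $n^2$ stored numbers. The recursive method of Blanchard, Zhang and Jaillet \cite{BZJ23b} divides the memory by $j$, at the price of $(C(n/j)\log(1/\eps))^j$ calls. With $n^{2-\delta}$ bits, this number is exponential in $n^\delta$. For $\eps\ge\exp(-n^{o(1)})$, every previous guarantee that we know of with $n^{2-\delta}$ bits is a power of $1/\eps$.

\paragraph{Memory--query trade-offs}
Woodworth and Srebro \cite{WS19} asked for the trade-off between memory and oracle calls in convex minimization. It is now known that a nearly linear number of calls is impossible with $n^{2-\delta}$ bits \cite{MSSV22,BZJ23a,CP23}. These lower bounds are at most polynomial in $n$. For the \emph{feasibility} problem, where the oracle may return any separating hyperplane, Blanchard \cite{Bla24} proved much more. There a power of $1/\eps$ is necessary for deterministic algorithms with $n^{2-\delta}$ bits, and for randomized ones with $n^{5/4-\delta}$ bits.

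\subsection{Problems}

These results leave the following questions.
\begin{itemize}
\item When $k\gg n$, can the rate $1/k^2$ be beaten without quadratic memory?
\item Does subquadratic memory force a power of $1/\eps$ in convex \emph{minimization}, as it does in deterministic feasibility?
\item A good preconditioner has $n^2$ entries. Must they be stored, or can they be recovered from the oracle on demand?
\end{itemize}

\subsection{Contributions}

\paragraph{Minimization with subquadratic memory}
Theorem~\ref{thm:main} gives a randomized scheme that minimizes any Lipschitz convex function over the unit ball with
\begin{equation}\label{eq:bounds}
O\big(n^{3/2}\log^4(n/\eps)\big)\ \text{bits}\qquad\text{and}\qquad
\big(n\log(n/\eps)\big)^{O\left(\log\left(2+\frac{\log(1/\eps)}{\log n}\right)\right)}\ \text{oracle calls}.
\end{equation}
At accuracy $\eps=n^{-\beta}$, with a constant $\beta\ge2$, this is $n^{O(\log\beta)}$ calls. FISTA needs $n^{\beta/2}$ and the subgradient method $n^{2\beta}$. So no lower bound of the form $\eps^{-c}$, with $c>0$ fixed, can hold for memory $n^{3/2+\delta}$. Corollary~\ref{cor:composite} transfers the result to \eqref{eq:P}.

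\paragraph{Compressed rounding}
The main tool is Theorem~\ref{thm:round}. For every norm given by an oracle, a linear map that makes it Euclidean up to a polynomial factor can be described by about $n^{3/2}$ bits. The entries of the map are regenerated from this description by further oracle calls.

\paragraph{Relation to known techniques}
Our sketches rest on the low-$M^*$ estimate \cite{PT86,Gor88}, and are decoded by Blackwell's averaging \cite{Bla56}. Random samples are replayed with a disperser \cite{Sip88}. The square root of a sum of gradient outer products is the metric of full-matrix AdaGrad \cite{DHS11}. To our knowledge, the compression of a rounding by sketches and probes, and its use to halve the logarithm of the condition number, are new.

\subsection{Paper organization}
Section~\ref{sec:prelim} fixes the model and collects standard tools. Section~\ref{sec:round} constructs the compressed rounding. Section~\ref{sec:min} uses it for minimization, and Section~\ref{sec:comp} treats \eqref{eq:P}.

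\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$, $\norm{\cdot}$ is the Euclidean or operator norm, and $\B$ is the Euclidean unit ball. The letters $g,g_j,\xi$ denote standard Gaussian vectors in $\R^n$. We use the model of \cite{WS19,MSSV22}.

\begin{definition}[Memory-bounded algorithm]
The algorithm holds a bit string of bounded length. Each query point is a function of this string. The next string is a randomized function of the current one and of the oracle's answer. The output is a function of the last string. Computation between queries is free, but random bits are lost unless stored. The oracle is a fixed map, so a repeated query receives the same answer.
\end{definition}

\paragraph{Parameters and precision}
Fix an integer $b$, and put
\[
\Lambda=2^b,\qquad P=\text{the power of two in }[nb,2nb),\qquad m=\lceil\sqrt n\,\rceil b\le P,\qquad N=P^{12}.
\]
We assume that $P^{40}\le\Lambda$ and $b\ge b_0$. All implicit constants are absolute, and the absolute constant $b_0$ is chosen last, so that $P$ dominates them.

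Vectors are stored with $O(b)$ bits per entry and error at most $\Lambda^{-30}$. The analysis refers to the exact vectors. A Gaussian vector of norm above $\Lambda$ is stored as $0$. This has probability at most $e^{-\Lambda}$, while the integrands below are at most $\Lambda^{O(1)}$. The effect is absorbed in the slack of our estimates and is not mentioned again.

\begin{definition}[Norm oracle]
A norm $V$ has \emph{ratio} $\Gamma$, a positive integer, if $\norm{x}/\Gamma\le V(x)\le\norm{x}$. Its dual ball $\cD$ then satisfies $\Gamma^{-1}\B\subset\cD\subset\B$. An \emph{oracle of accuracy} $\alpha$ is a fixed map $x\mapsto w(x)\in\cD$, with dyadic entries of $O(b)$ bits, such that $\ip{w(x)}{x}\ge V(x)-\alpha\norm{x}$.
\end{definition}

Suppose that $\alpha\le\Lambda^{-20}$ and $\norm{x}\le\Lambda^6$, and let $w$ be the answer at a point within $\Lambda^{-20}$ of $x$. Then
\begin{equation}\label{eq:approx}
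V(x')\ge V(x)+\ip{w}{x'-x}-\Lambda^{-13}\qquad\text{for all }x'.
\end{equation}
This is all that we use about rounded queries, so we still write $w(x)$ for such an answer.

\begin{lemma}[Gordon \cite{Gor88}]\label{lem:gordon}
Let $T$ be a closed subset of the unit sphere and $Z$ an $n\times m$ standard Gaussian matrix. With probability at least $1-e^{-t^2/2}$,
\[
\min_{y\in T}\norm{Z^\top y}\ge\sqrt{m-1}-\E\max_{y\in T}\ip{g}{y}-t .
\]
\end{lemma}

\begin{lemma}\label{lem:hermite}
Let $A,A':\R^n\to\R^n$ be smooth and bounded, with bounded derivatives. Let $g,g'$ be jointly Gaussian with $\E\,gg'^\top=\varrho I$ and $|\varrho|<1$. Then
\[
\E\ip{\nabla A(g)}{\nabla A'(g')}\le\frac{2}{1-\varrho^2}\big(\E\norm{A(g)}^2\;\E\norm{A'(g)}^2\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
In terms of the Hermite components of degree $j$, the left side is $\sum_{j\ge1}j\varrho^{j-1}\ip{A_j}{A'_j}_{L^2}$. Use $j|\varrho|^{j-1}\le1/(1-|\varrho|)$ and Cauchy--Schwarz.
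\end{proof}

\begin{lemma}[Dispersers]\label{lem:seed}
Let $\pi$ be a probability on a finite set $\Omega$, let $H$ be a positive integer, and suppose that $pN>\ln(2H|\Omega|)$. There is a table with $H|\Omega|$ rows in $\Omega^N$ such that every $E\subset\Omega$ with $\pi(E)\ge p$ is missed by less than a fraction $1/H$ of the rows.
\end{lemma}
\begin{proof}
Draw all entries independently from $\pi$. A given $E$ is missed by $|\Omega|$ given rows with probability at most $e^{-pN|\Omega|}$. There are at most $(2H|\Omega|)^{|\Omega|}$ choices of $E$ and of the rows.
\end{proof}

\begin{lemma}[Linear algebra in small space]\label{lem:algebra}
Let $\Lambda^{-2}I\preceq S\preceq\Lambda I$ be a rational symmetric matrix whose entries have a common denominator of $O(b)$ bits and are supplied by a subroutine. One can compute $\det S$, and any entry of $S^{-1/4}$ to any accuracy $\Lambda^{-O(1)}$, with $O(nb)$ bits and $P^{O(1)}$ calls to the subroutine.
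\end{lemma}
\begin{proof}
Let $A$ be an integer matrix with entries of $O(b)$ bits. Modulo a prime in $(n,P^{O(1)}]$, the traces of $A,\dots,A^n$ are obtained by repeated matrix--vector products, in $O(nb)$ bits. Newton's identities then give $\det A$ modulo that prime, as in \cite{Csa76}. Since $|\det A|\le2^{O(nb)}$, incremental Chinese remaindering over $O(nb)$ primes recovers $\det A$ in $O(nb)$ bits.

Cramer's rule now gives any entry of $(S+tI)^{-1}$, for positive rational $t$ of $O(b)$ bits. Finally,
\[
S^{-1/4}=\frac1{\pi\sqrt2}\int_\R e^{3u/4}(S+e^uI)^{-1}\,du .
\]
The integrand is analytic in $|\operatorname{Im}u|<\pi$ and decays exponentially. The trapezoidal rule with $O(b^2)$ rounded nodes therefore has the required accuracy \cite{TW14}.
\end{proof}

\section{A compressed rounding scheme}\label{sec:round}

Let $V$ have ratio $\Gamma\le\Lambda$ and an oracle of accuracy $\Lambda^{-20}$. We first change coordinates so as to reduce the ratio to about $\sqrt\Gamma$, and then iterate.

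\subsection{Sketches and probes}

A \emph{record} is a short string from which at most $N$ vectors of $\cD$ can be regenerated by calling the oracle. To a list of records we attach
\begin{equation}\label{eq:S}
S=\Gamma^{-2}I+\sum_w ww^\top,\qquad X=P^6S^{-1/4},\qquad \ell=\E\,V(Xg),
\end{equation}
where $w$ runs over all the regenerated vectors. The matrices $S$ and $X$ are never stored. Our aim is to make $\ell$ polynomially small. There are two kinds of records, according to the typical length of $Xw(Xg)$.

\paragraph{Observation I: long gradients can be sketched}
A vector of $\cD$ is determined by $m$ Gaussian measurements, up to an error of order $\ell/\sqrt m$ in the norm $\norm{X\cdot}$. Longer gradients can therefore be stored in $m$ numbers each.

Given a stored matrix $G\in\R^{n\times m}$ and $a\in\cD$, the \emph{sketch record} of $a$ is $y=G^\top a$. It regenerates one vector $\bar w\in\cD$, by
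\begin{equation}\label{eq:decode}
d_0=0,\qquad w_t=w(Gd_{t-1}),\qquad d_t=d_{t-1}+y-G^\top w_t,\qquad \bar w=\frac1N\sum_{t=1}^Nw_t .
\end{equation}

\paragraph{Observation II: short gradients force curvature}
If the gradients are shorter than $\ell/\sqrt m$, then the Hessian of $V$, averaged over a random three-dimensional slice, has about $m$ significant eigenvalues. They can be detected near the slice, so that four stored vectors are worth $m$ cuts. Since $V$ need not be smooth, the samples must be placed where the curvature is concentrated. A line search with a random slope does this.

Put $\eta=\Lambda^{-4}$ and $\sigma=P^4\eta$. Given vectors $u_0,\dots,u_3$ and an integer $\Theta\in[V(u_3),V(u_3)+2]$ with $\Theta\ge1$, write
\[
x(s,\xi)=u_0+s_1u_1+s_2u_2+s_3u_3+\xi .
\]
A \emph{probe} consists of three steps.
\begin{enumerate}[itemsep=0pt]
\item Draw $\xi$, and draw $s_1,s_2,\theta,\upsilon$ uniformly in $[-1,1]$, all independently.
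\item Compute a $\Lambda^{-12}$-minimizer $t^*$ of $t\mapsto V(x((s_1,s_2,t),\xi))-\Theta\theta t$ on $[-2,2]$. By \eqref{eq:approx}, $O(b)$ bisection steps suffice, keeping the best midpoint.
\item Return $w(\hat x)$, where $\hat x=x((s_1,s_2,t^*+\sigma\upsilon),\xi)$.
\end{enumerate}
The answer is a function of the rounded draws. These range over a set $\Omega$ of size $2^{O(nb)}$, with some law $\pi$. Fix a table from Lemma~\ref{lem:seed} with $p=P^{-10}$ and $H=\Lambda^3(3\Lambda)^n$. This is possible because $pN=P^2$.

A \emph{probe record} consists of $u_0,\dots,u_3,\Theta$ and a \emph{seed}, which is the index of a row of the table. It has $O(nb)$ bits, and regenerates the answers of the $N$ probes in that row.

The absolute constant $c_0>0$ in the next algorithm is fixed in the proof of Theorem~\ref{thm:halve}. We may assume that $c_0m\ge1$.

\begin{algorithm}[One halving step]\label{alg:halve}
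Start with no records. For each phase $i=0,\dots,b-1$, draw an $n\times m$ standard Gaussian matrix $Z$ and store $G=XZ$. Then perform $P^3$ trials, each of one of the following two types, chosen by a fair coin.
\begin{itemize}[itemsep=0pt]
\item Draw $g$ and form the sketch record of $w(Xg)$. Keep it if it increases $\ln\det S$ by at least $1$.
\item Draw $g_0,\dots,g_3$ and a uniform seed, and form the probe record with $u_j=Xg_j$. Keep it if it increases $\ln\det S$ by at least $c_0m$.
\end{itemize}
The final list of records defines $Y=S^{-1/4}/(4P^8)$.
\end{algorithm}

Regenerating a record uses only stored data and the oracle. It does not use the matrix $X$ that was current when the record was made.

\subsection{Properties of the scheme}

\subsubsection{Main results}

\begin{theorem}[Halving]\label{thm:halve}
Algorithm~\ref{alg:halve} uses $O(n^{3/2}b^3)$ bits and $P^{O(1)}$ oracle calls. Afterwards, any entry of $Y$ can be computed to any accuracy $\Lambda^{-O(1)}$ with $P^{O(1)}$ calls and $O(nb^2)$ further bits. With probability at least $1-\Lambda^{-1/50}$,
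\[
\frac{2\norm{y}}{P^{13}\sqrt\Gamma}\le V(Yy)\le\frac{\norm{y}}2\qquad\text{for all }y .
\]
\end{theorem}

\begin{theorem}[Compressed rounding]\label{thm:round}
Let $V$ have ratio $\Gamma_0\le\Lambda$ and an oracle of accuracy $\Lambda^{-30}$. Put $J=\lceil\log_2\max\{1,\log\Gamma_0/\log P\}\rceil$. With $O(n^{3/2}b^4)$ bits and $P^{O(J+1)}$ calls one can build a description of a matrix $Y$ such that $V\circ Y$ has ratio $P^{29}$, with probability at least $1-b\Lambda^{-1/50}$. Each entry of $Y$ can be computed from the description within the same bounds.
\end{theorem}

\subsubsection{Proof of Theorem \ref{thm:halve}}

We measure curvature by the second difference
\[
\delta_y(x)=V(x+y)+V(x-y)-2V(x).
\]
As a function of $y$, it is non-negative, convex and even.

\begin{lemma}[Basic bounds]\label{lem:basic}
The following hold throughout Algorithm~\ref{alg:halve}.
\begin{enumerate}[label=\rm(\roman*),itemsep=0pt]
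\item At most $2P$ records are kept, of which $O(\sqrt n)$ are probe records.
\item $x^\top Sx\le P^{14}V(x)^2$, $\norm{X}\le\Lambda$ and $\norm{X^{-1}}\le P^{-5/2}$.
\item $X^2$ and $\ell$ do not increase when a record is added.
\item $\norm{Xw}\le2\ell$ for $w\in\cD$, and $V(Xy)\le2\ell\norm{y}$.
\item $\E\,\delta_{Xy}(x_0+vXg)\le2\ell\norm{y}^2$ for all $x_0,y$ and $v\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
After $K$ records, $\ln\det S$ has increased by at least $K$ and by at most $n\ln(\Gamma^2(1+NK))$. The latter is less than $2nb$ as long as $K\le3P$. So the total increase never exceeds $2nb\le2P$, which gives (i).

Each term of $x^\top Sx$ in \eqref{eq:S} is at most $V(x)^2$, and there are at most $P^{14}$ terms. Together with $S\succeq\Gamma^{-2}I$ this gives (ii). Part (iii) follows from the operator monotonicity of the square root and Jensen's inequality. Part (iv) follows from $\ell\ge\E|\ip{Xw}{g}|=\sqrt{2/\pi}\,\norm{Xw}$.

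For (v), differentiate $t\mapsto\E V(x_0+X(vg+ty))$ twice. Gaussian integration by parts gives the value $v^{-1}\E[\ip{\nabla V}{Xy}\ip{g}{y}]$, which is at most $2\ell\norm{y}^2$ by (iv).
\end{proof}

Put $\ell_i=2^{b-i}P^{14}$. Initially $\ell\le P^6\sqrt{\Gamma n}\le\ell_0$. In the next three lemmas we fix a phase $i$ that starts with $\ell\le\ell_i$, and write $r=8\ell_i/\sqrt m$.

\begin{lemma}[Long gradients]\label{lem:sketch}
With probability at least $1-2e^{-m/32}$ over $Z$, the following holds during the whole phase: if $a\in\cD$ and $\norm{Xa}\ge2r$, then the sketch record of $a$ passes the test.
\end{lemma}
\begin{proof}
Let $X_0$ be the value of $X$ at the start of the phase. Consider
\[
T=\{X_0v/r:\ v\in2\cD,\ \norm{X_0v}=r\}.
\]
If $T$ is non-empty, its Gaussian width is at most $2\ell_i/r=\sqrt m/4$. Apply Lemma~\ref{lem:gordon} with $t=\sqrt m/4$, and rescale. With the stated probability, we have $\norm{Z}\le P^2$ and
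\begin{equation}\label{eq:escape}
v\in2\cD,\quad\norm{X_0v}\ge r\quad\Longrightarrow\quad\norm{Z^\top X_0v}\ge r\sqrt m/4=2\ell_i .
\end{equation}

Now consider \eqref{eq:decode}. We have $\norm{G^\top w}\le3P^2\ell_i$ on $\cD$. Also
\[
\ip{d_{t-1}}{y-G^\top w_t}=\ip{Gd_{t-1}}{a-w_t}\le1,
\]
by the accuracy of the oracle. Hence $\norm{d_N}^2\le N(36P^4\ell_i^2+2)$, and so $\norm{G^\top(a-\bar w)}=\norm{d_N}/N\le\ell_i$.

By \eqref{eq:escape} and Lemma~\ref{lem:basic}(iii), $\norm{X(a-\bar w)}\le\norm{X_0(a-\bar w)}<r$. Thus $\norm{X\bar w}\ge r$, and
\[
\bar w^\top S^{-1}\bar w\ge\norm{S}^{-1/2}P^{-12}\norm{X\bar w}^2\ge r^2/P^{19}\ge2 .
\]
Adding $\bar w\bar w^\top$ to $S$ therefore multiplies $\det S$ by at least $3$.
\end{proof}

For the probe records, let $s$ be uniform in $[-1,1]^3$ and define
\[
\bar V(x)=\E_\xi V(x+\xi),\qquad M=\E_s\nabla^2\bar V(x(s,0)),\qquad\widehat M=XMX .
\]
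The matrices $M$ and $\widehat M$ depend on $g_0,\dots,g_3$. Since $V$ is $1$-Lipschitz, $0\preceq M\preceq I$, and the third derivative of $\bar V$ in a direction $z$ is at most $\norm{z}^3$ in absolute value.

\begin{lemma}[Short gradients]\label{lem:curv}
Suppose that $\ell\ge\ell_i/2$ and $\Pp(\norm{Xw(Xg)}\ge2r)<1/m$. Then
\[
\E\tr\widehat M\ge0.45\,\ell,\qquad\E\norm{\widehat M}_F^2\le C_1\ell^2/m,
\]
where $C_1$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $U(y)=\bar V(Xy)$ and $y_s=g_0+\sum_js_jg_j$, so that $\widehat M=\E_s\nabla^2U(y_s)$. For fixed $s$, the vector $y_s$ has the law of $vg$, with $v=(1+\norm{s}^2)^{1/2}\in[1,2]$.

Integration by parts and convexity give
\[
\E\tr\nabla^2U(vg)=v^{-2}\E\ip{\nabla U(vg)}{vg}\ge v^{-2}\big(\E U(vg)-U(0)\big)\ge\ell/2-\sqrt n .
\]
Here we used $U(y)\ge V(Xy)$ and $U(0)\le\sqrt n$. Since $\ell\ge P^{14}$, the first claim follows.

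We next bound the gradient of $U$. By the hypothesis and Lemma~\ref{lem:basic}(iv), $\E\norm{Xw(Xg)}^2=O(\ell^2/m)$. Apply \eqref{eq:approx} at $x'=x\pm\eta Xe_j$, where $(e_j)$ is the standard basis. At every point of differentiability,
\[
\norm{X(w(x)-\nabla V(x))}\le\eta^{-1}\sum_j\big(\delta_{\eta Xe_j}(x)+\Lambda^{-13}\big).
\]
For $x=Xg$, the right side has mean at most $\ell/m$ by Lemma~\ref{lem:basic}(v). The left side is at most $4\ell$. Hence $\E\norm{X\nabla V(Xg)}^2=O(\ell^2/m)$.

The map $\nabla V$ is homogeneous of degree zero. The laws of $vg+X^{-1}\xi$ and $vg$ differ by at most $\sqrt n\norm{X^{-1}}\le1/m$ in total variation. By Jensen's inequality,
\begin{equation}\label{eq:short}
\E\norm{\nabla U(vg)}^2=O(\ell^2/m)\qquad(1\le v\le2).
\end{equation}

Let $s'$ be an independent copy of $s$. The correlation $\varrho$ of $y_s$ and $y_{s'}$ satisfies
\[
1-\varrho^2=1-\frac{(1+\ip{s}{s'})^2}{(1+\norm{s}^2)(1+\norm{s'}^2)}\ge\frac{\norm{s-s'}^2}{16}.
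\]
Lemma~\ref{lem:hermite} and \eqref{eq:short} give
\[
\E\norm{\widehat M}_F^2=\E\ip{\nabla^2U(y_s)}{\nabla^2U(y_{s'})}\le O(\ell^2/m)\;\E\norm{s-s'}^{-2}.
\]
The last expectation is finite because $s$ is three-dimensional.
\end{proof}

The next lemma is the central estimate. It says that wherever the slice has curvature, the recorded gradients vary.

\begin{lemma}[Probes detect curvature]\label{lem:probe}
Suppose that $\ell\ge P^{14}$, and let $S'$ be $S$ with the new probe record added. There is $\cE\ge0$, depending only on $g_0,\dots,g_3$, with $n\,\E\cE\le\ell/10$ and the following property. For all but a fraction $\Lambda^{-3}$ of the seeds,
\begin{equation}\label{eq:detect}
z^\top Mz\le4\norm{z}\sqrt{z^\top S'z}+\cE\norm{X^{-1}z}^2\qquad\text{for all }z .
\end{equation}
\end{lemma}
\begin{proof}
Define the largest local curvature, and the curvature along the search line, by
\[
\kappa(x)=\eta^{-2}\max_{\norm{y}\le1}\delta_{\eta Xy}(x),\qquad\kappa_3(x)=\sigma^{-2}\delta_{\sigma u_3}(x).
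\]
Inside expectations over $(s,\xi)$, these are evaluated at $x=x(s,\xi)$.

\emph{Step 1: the search line sees most of the curvature.} The ball $\B$ lies in the convex hull of the points $\pm\sqrt n\,e_j$. So $\kappa\le\eta^{-2}\sum_j\delta_{\eta\sqrt nXe_j}$, and Lemma~\ref{lem:basic}(v) gives $\E\kappa\le2n^2\ell$.

Condition on $s,\xi$ and $x$, and suppose that $\kappa(x)>0$. Then $g_3$ is Gaussian with covariance at least $I/2$. The set
\[
\{y:\ \delta_{\eta Xy}(x)<\eta^2\kappa(x)\}
\]
is open, convex and symmetric, and it omits a point of $\B$. It therefore lies in a slab of width $2$. The event $\kappa>P^8\kappa_3$ says that $P^4g_3$ belongs to this set, so its conditional probability is at most $2P^{-4}$. Thus
\[
\cE_0:=\E_{s,\xi}\big[\kappa\,\one\{\kappa>P^8\kappa_3\}\big]\qquad\text{satisfies}\qquad\E\cE_0\le4\ell/P^2 .
\]
From now on $g_0,\dots,g_3$ are fixed.

\emph{Step 2: probes are placed according to $\kappa_3$.} Fix $s_1,s_2,\xi$ and $t\in[-1,1]$. Let $q_-\le q_+$ be the backward and forward difference quotients of $V$ along the search line, at $t$ and with step $\sigma$. They lie in $[-\Theta,\Theta]$, and $q_+-q_-=\sigma\kappa_3$. If
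\[
q_-+\Lambda^{-12}/\sigma<\Theta\theta<q_+-\Lambda^{-12}/\sigma,
\]
then $|t^*-t|<\sigma$ by convexity. Since $2\Lambda^{-12}\le\sigma^2$, this has probability at least $\sigma(\kappa_3-1)/(2\Theta)$.

The density of $t^*+\sigma\upsilon$ at $t$ is therefore at least $(\kappa_3-1)/(4\Theta)$. For every Borel set $E$ we get $\E_{s,\xi}[\kappa_3\one_E]\le2\Theta\,\Pp(\hat x\in E)+1$. With Step 1,
\begin{equation}\label{eq:mass}
\E_{s,\xi}[\kappa\one_E]\le P^8\big(2\Theta\,\Pp(\hat x\in E)+1\big)+\cE_0 .
\end{equation}

\emph{Step 3: a fresh probe is rarely an outlier.} Take a $\Gamma^{-1}$-net of the unit sphere with at most $(3\Gamma)^n$ points. For each net point $z'$, take the largest threshold that $|\ip{w}{z'}|$ reaches with probability at least $p$, where $w$ is the answer of a fresh probe. By Lemma~\ref{lem:seed}, for all but a fraction $\Lambda^{-3}$ of the seeds, every one of these thresholds is reached by some recorded answer $w_j$.

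Fix such a seed. Since $\cD\subset\B$, passing from the net to an arbitrary $z$ gives
\[
\Pp\big(|\ip{w}{z}|>\max_j|\ip{w_j}{z}|+2\norm{z}/\Gamma\big)<p .
\]
Both $\max_j|\ip{w_j}{z}|$ and $\norm{z}/\Gamma$ are at most $\sqrt{z^\top S'z}$. Hence
\begin{equation}\label{eq:outlier}
\Pp\big(|\ip{w}{z}|>3\sqrt{z^\top S'z}\big)<p\qquad\text{for all }z .
\end{equation}

\emph{Step 4: curvature is bounded by the range of the slopes.} By homogeneity we may assume that $\norm{X^{-1}z}=1$, so that $1\le\norm{z}\le\Lambda$. Put
\[
\tau=\eta/2,\qquad h=4\sqrt{z^\top S'z},\qquad q(x)=\big(V(x+\tau z)-V(x)\big)/\tau,
\]
and let $E=\{x:\ q(x-\tau z)>h\ \text{ or }\ q(x)<-h\}$. If $\hat x\in E$, then \eqref{eq:approx} gives $|\ip{w(\hat x)}{z}|>h-\Lambda^{-13}/\tau\ge3h/4$. So $\Pp(\hat x\in E)\le p$ by \eqref{eq:outlier}.

Let $\tilde q$ be $q$ clipped to $[-h,h]$. We have $q(x)-q(x-\tau z)=\delta_{\tau z}(x)/\tau\ge0$. Clipping changes this difference only if $q(x)>h$ or $q(x-\tau z)<-h$. In these cases $x+\tau z\in E$ or $x-\tau z\in E$, respectively. By one-dimensional convexity,
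\[
\delta_{\tau z}(x)\le\delta_{2\tau z}(x\pm\tau z)\le\eta^2\kappa(x\pm\tau z).
\]
Therefore
\[
\frac{\delta_{\tau z}(x)}{\tau^2}\le\frac{\tilde q(x)-\tilde q(x-\tau z)}{\tau}+4\sum_\pm(\kappa\one_E)(x\pm\tau z).
\]

Take expectations over $(s,\xi)$. The left side is at least $z^\top Mz-1$, because $\tau\norm{z}^3\le1$. A shift by $\tau z$ changes the law of $\xi$ by at most $\tau\norm{z}/\sqrt{2\pi}$ in total variation. So the first term on the right contributes at most $h\norm{z}$. On $\Lambda\B$ the same shift changes the density by a factor of at most $2$. So the second term contributes at most $16\,\E_{s,\xi}[\kappa\one_E]+1$.

By \eqref{eq:mass}, we obtain \eqref{eq:detect} with
\[
\cE=16\big(P^8(2\Theta p+1)+\cE_0\big)+2 .
\]
Finally $\E\Theta\le\ell+2$, so $n\,\E\cE\le100\ell/P+17P^9\le\ell/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:halve}]
\emph{Resources.} We store $b$ matrices $G$, at most $2P$ sketch records and $O(\sqrt n)$ probe records. This takes $O(nmb^2+n^{3/2}b)=O(n^{3/2}b^3)$ bits. An entry of $S$ is computed by regenerating the vectors one at a time, with $P^{O(1)}$ calls and $O(nb^2)$ bits of workspace. Lemma~\ref{lem:algebra} then supplies $\det S$ and the entries of $X$ and $Y$.

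\emph{Progress of one trial.} Consider a phase that starts with $\ell\le\ell_i$ and in which the conclusion of Lemma~\ref{lem:sketch} holds. We claim that, as long as $\ell>\ell_{i+1}$, each trial keeps a record with conditional probability at least $1/(4P)$.

If $\Pp(\norm{Xw(Xg)}\ge2r)\ge1/m$, this follows from Lemma~\ref{lem:sketch}. Otherwise, consider a probe record and put
\[
Q=S^{1/4}S'^{-1/2}S^{1/4},\qquad\text{so that}\quad0\prec Q\preceq I .
\]
Let $(v_j,\lambda_j)$ be the orthonormal eigenpairs of $S'$. Since $X^{-2}\preceq P^{-12}S'^{1/2}$, inequality \eqref{eq:detect} gives $v_j^\top Mv_j\le(4+P^{-12}\cE)\sqrt{\lambda_j}$. Hence
\[
\tr(Q\widehat M)=P^{12}\tr(S'^{-1/2}M)\le4nP^{12}+n\cE .
\]
For the exceptional seeds we use $\tr(Q\widehat M)\le n\Lambda^2$. Altogether $\E\tr(Q\widehat M)\le\ell/5$. By Lemma~\ref{lem:curv} and Cauchy--Schwarz,
\[
\frac\ell4\le\E\tr\big((I-Q)\widehat M\big)\le\big(\E\norm{I-Q}_F^2\big)^{1/2}\big(C_1\ell^2/m\big)^{1/2}.
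\]
Set $c_0=1/(32C_1)$. Then $\E\norm{I-Q}_F^2\ge2c_0m$, while always $\norm{I-Q}_F^2\le n$. So $\norm{I-Q}_F^2\ge c_0m$ with probability at least $c_0m/n\ge1/P$. On this event the record is kept, because
\[
\ln\det S'-\ln\det S=-2\ln\det Q\ge2\tr(I-Q)\ge2\norm{I-Q}_F^2 .
\]
This proves the claim.

\emph{Conclusion.} A phase has $P^3$ trials and keeps at most $2P$ records. By a binomial tail bound, it ends with $\ell\le\ell_{i+1}$ except with probability $e^{-P}$. The total failure probability is at most $b(2e^{-m/32}+e^{-P})\le\Lambda^{-1/50}$. Outside this event, the algorithm ends with $\ell\le P^{14}$.

Since $Y=X/(4P^{14})$, Lemma~\ref{lem:basic}(iv) gives $V(Yy)\le\norm{y}/2$. For the lower bound, let $x=Xy$. By Cauchy--Schwarz and Lemma~\ref{lem:basic}(ii),
\[
P^{12}\norm{y}^2=x^\top S^{1/2}x\le\norm{x}\sqrt{x^\top Sx}\le\Gamma P^7V(x)^2 .
\]
Hence $V(Yy)\ge\norm{y}/(4P^{23/2}\sqrt\Gamma)$, which is more than we claimed.
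\end{proof}

\subsubsection{Proof of Theorem \ref{thm:round}}

\begin{proof}
Start with $Y_0=I$. Suppose that $V_j=V\circ Y_j$ has ratio $\Gamma_j\le\Lambda$. If $\Gamma_j\le P^{29}$, stop.

Otherwise we need an oracle for $V_j$. Note that $\norm{Y_j}\le\Gamma_0\le\Lambda$. Given $y$, multiply $Y_j^\top w(Y_jy)$ by $1-\Lambda^{-25}$ and round it. The dual ball of $V_j$ contains $\Lambda^{-1}\B$, so the result stays in that dual ball. This is an oracle of accuracy $\Lambda^{-20}$.

Run Algorithm~\ref{alg:halve} on $V_j$, keep its records, and call its output $Y'$. Let $Y_{j+1}$ be $Y_jY'$, rounded by a fixed deterministic procedure. By Theorem~\ref{thm:halve}, $V_{j+1}$ has ratio
\[
\Gamma_{j+1}=\lceil P^{13}\sqrt{\Gamma_j}\,\rceil\le\min\{\Gamma_j,\ P^{14}\sqrt{\Gamma_j}\}.
\]
By induction $\Gamma_j\le P^{28}\Gamma_0^{2^{-j}}$. We therefore stop after at most $J\le b$ levels.

An entry of $Y_{j+1}$ costs $P^{O(1)}$ entries of $Y_j$ and $P^{O(1)}$ calls to the original oracle. So does the construction of level $j+1$. The total cost is $P^{O(J+1)}$. Records and workspaces add up over the levels, to $O(n^{3/2}b^4)$ bits. A union bound gives the probability.
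\end{proof}

\section{Minimization with subquadratic memory}\label{sec:min}

Let $f:\B\to\R$ be convex, with $|f(0)|\le1$. At $x\in\B$, the oracle returns $f(x)$ and a subgradient of norm at most $1$.

\subsection{The scheme}

We first remove the constraint. With $t=\max\{1,\norm{x}\}$, put
\[
\phi(x)=t\,f(x/t)+3(t-1).
\]
Let $v$ be the oracle's subgradient at $x/t$, and let $c=f(x/t)-\ip{v}{x/t}+3\in[0,4]$. For all $x'$,
\[
\phi(x')\ge\ip{v}{x'}+c\max\{1,\norm{x'}\}-3,
\]
with equality at $x'=x$. So $\phi$ has the subgradient $v$ at $x\in\B$, and $v+cx/t$ at $x\notin\B$. It is thus convex and $5$-Lipschitz, and its oracle costs one call. Moreover $\phi(x)\ge f(x/t)+t-1$. In particular, $\phi^\star:=\min\phi=\min_\B f$.

For a level $\lambda$ and a point $x$ with $\phi(x)<\lambda$, consider the Macbeath region \cite{Mac52}
\[
K(x)=\{h:\ \phi(x+h)\le\lambda,\ \phi(x-h)\le\lambda\},
\]
and let $\norm{\cdot}_{K(x)}$ be the norm whose unit ball it is. The scheme rounds this body. It then either moves to a point with a larger Macbeath region or halves the error.

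Put $\rho=P^{31}$ and $\zeta=P^{-4}$. For $1\le j\le n$, define the caps
\[
\cQ_{\pm j}=\{y\in\rho\B:\ \pm y_j\ge\rho/(2\sqrt n)\}.
\]
A \emph{run} on a closed convex set $\cQ\subset\rho\B$ means $P^{71}$ steps of the projected subgradient method, with steps of length $\zeta$. It returns the best point found.

\begin{algorithm}[Limited-memory minimization]\label{alg:main}
Start with $x=0$ and $\Delta=1$. While $\Delta>\eps$, choose a dyadic level $\lambda\in[\phi(x)+2\Delta,\phi(x)+3\Delta]$ and perform the following stage.
\begin{enumerate}[itemsep=0pt]
\item Discard all records. Use Theorem~\ref{thm:round} to obtain $Y$ with $P^{-29}\norm{y}\le\norm{Yy}_{K(x)}\le\norm{y}$. Put $\psi(y)=\phi(x+Yy)$.
\item Perform a run for $\psi$ on each cap. If some run returns $y$ with $\psi(y)\le\phi(x)+7\zeta\Delta$, replace $x$ by $x+Yy/(4n)$ and return to step 1.
\item Otherwise, perform a run for $\psi$ on $\rho\B$, with result $y$. Replace $x$ by $x+Yy$ and $\Delta$ by $\Delta/2$. This ends the stage.
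\end{enumerate}
Output the projection of $x$ onto $\B$. Abort if the resource bounds \eqref{eq:bounds} are exceeded.
\end{algorithm}

\subsection{Convergence properties}

\subsubsection{Main result}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $0<\eps\le1/4$, and take $b=\lceil C\log(n/\eps)\rceil$ for a sufficiently large absolute constant $C$. Algorithm~\ref{alg:main} uses
\[
O\big(n^{3/2}\log^4(n/\eps)\big)\ \text{bits}\qquad\text{and}\qquad
\big(n\log(n/\eps)\big)^{O\left(\log\left(2+\frac{\log(1/\eps)}{\log n}\right)\right)}\ \text{oracle calls}.
\]
With probability at least $1-\eps$, its output $x\in\B$ satisfies $f(x)\le\min_\B f+\eps$.
\end{theorem}

\begin{remark}
The theorem counts oracle calls and bits only. The constant in the exponent is large, and the table of Lemma~\ref{lem:seed} is not explicit, so this is not a practical method. There is no conflict with \cite{Bla24}. The scheme is randomized, uses more than $n^{5/4}$ bits, and relies on all answers coming from one convex function.
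\end{remark}

\subsubsection{Proof of Theorem \ref{thm:main}}

We shall maintain the inequalities
\begin{equation}\label{eq:inv}
\phi(x)\le\lambda-\Delta,\qquad\lambda\le\phi^\star+4\Delta .
\end{equation}
They imply $(\Delta/5)\B\subset K(x)\subset5\B$. So $(\Delta/5)\norm{\cdot}_{K(x)}$ has ratio $\Gamma_0=25/\Delta\le25/\eps\le\Lambda$. Step 1 applies Theorem~\ref{thm:round} to this norm and rescales the result. The next lemma provides the oracle.

\begin{lemma}\label{lem:gauge}
Under \eqref{eq:inv}, an oracle of accuracy $\Lambda^{-30}$ for this norm can be implemented with $O(b)$ calls to $\phi$ and $O(nb)$ bits.
\end{lemma}
\begin{proof}
Given $h\ne0$, bisection finds $t>0$ and a sign $s$ with
\[
\phi(x+sth)>\lambda,\qquad\max_\pm\phi(x\pm th)\le\lambda+\Lambda^{-40}.
\]
Let $v$ be $s$ times the subgradient at $x+sth$. Then $\ip{v}{h'}\le\ip{v}{th}$ for all $h'\in K(x)$, and $\ip{v}{th}\ge\Delta$. So $w=v/\ip{v}{th}$ lies in the polar of $K(x)$, and $\ip{w}{h}=1/t$. By convexity and \eqref{eq:inv}, $\norm{th}_{K(x)}\le1+\Lambda^{-39}$. It remains to multiply $w$ by $\Delta/5$, shrink it slightly and round it.
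\end{proof}

\begin{lemma}\label{lem:run}
Assume \eqref{eq:inv} and that step 1 has succeeded. If $(1-\zeta)\bar y\in\cQ$, then a run on $\cQ$ returns $y$ with $\psi(y)\le\psi(\bar y)+6\zeta\Delta$.
\end{lemma}
\begin{proof}
Let $y^\circ=(1-\zeta)\bar y$. Since $\psi\le\lambda$ on $\B$, convexity gives $\psi\le\psi(\bar y)+4\zeta\Delta$ on $y^\circ+\zeta\B$. Suppose that an iterate $y_t$ has $\psi(y_t)>\psi(\bar y)+5\zeta\Delta$. Its subgradient $v_t$ then satisfies
\[
\ip{v_t}{y_t-y^\circ}\ge\zeta\norm{v_t}+\zeta\Delta .
\]
In particular $\norm{v_t}\ge\Lambda^{-2}$, so the direction of $v_t$ is computed accurately. The step decreases $\norm{y_t-y^\circ}^2$ by at least $\zeta^2/2$, rounding included. This can happen at most $8\rho^2/\zeta^2<P^{71}$ times in a row. The remaining slack $\zeta\Delta$ covers the error in comparing values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
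Suppose first that every rounding succeeds. We show by induction that each stage starts with $\phi(x)\le\phi^\star+\Delta$. This holds initially. It implies \eqref{eq:inv} at the start of the stage, with $\phi(x)\le\lambda-2\Delta$.

\emph{A stage has at most $P$ moves.} Consider a move in step 2, and let $h=Yy$. Then $\phi(x+h)\le\phi(x)+8\zeta\Delta\le\lambda$, and
\[
\norm{h}_{K(x)}\ge P^2/(2\sqrt n)\ge32n .
\]
Put $\alpha=1/(2n)$, so that the new point is $x'=x+\alpha h/2$. The level set contains both $x+K(x)$ and the segment $[x,x+h]$. Taking convex combinations gives
\[
K(x')\supset(1-\alpha)K(x)+\tfrac\alpha2[-h,h].
\]
In a symmetric convex body $K$, the longest chord in any direction is the central one. Hence $\vol(K+[-a,a])\ge(1+\norm{a}_K)\vol K$. It follows that $\vol K(x')\ge\frac12\cdot8\vol K(x)$. The volume still doubles after $x'$ is rounded.

As long as \eqref{eq:inv} holds, there is room for at most $n\log_2(25/\Delta)<P$ doublings. Each move increases $\phi(x)$ by at most $9\zeta\Delta$, and $9P\zeta\le1$. So \eqref{eq:inv} holds throughout the stage.

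\emph{The stage halves the error.} Suppose that step 3 is reached, and let $y^\star$ minimize $\psi$. If $\norm{y^\star}>\rho$, then $\bar y=\rho y^\star/\norm{y^\star}$ satisfies $\psi(\bar y)\le\phi(x)$, and $(1-\zeta)\bar y$ lies in one of the caps. By Lemma~\ref{lem:run}, step 2 would have made a move. So $\norm{y^\star}\le\rho$. The last run then gives a value at most $\phi^\star+6\zeta\Delta$, which is below $\phi^\star+\Delta/2$ even after rounding. This completes the induction. At the end $\phi(x)\le\phi^\star+\eps$, and projection onto $\B$ does not increase $\phi$.

\emph{Resources and probability.} There are at most $b$ stages and $2Pb$ roundings. Each rounding is followed by $P^{O(1)}$ products with $Y$ or $Y^\top$. Theorem~\ref{thm:round} and Lemma~\ref{lem:gauge} give $O(n^{3/2}b^4)$ bits and $P^{O(J+1)}$ calls, where
\[
J+1=O\big(\log(2+\log(1/\eps)/\log n)\big).
\]
The probability that some rounding fails is at most $2Pb^2\Lambda^{-1/50}$, which is at most $\eps$ when $C$ is large.
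\end{proof}

\section{Composite problems}\label{sec:comp}

We return to \eqref{eq:P}. One oracle call at $x$ returns $F(x)$, $\nabla F(x)$, the point $x^+=\prox_{\mu R}(x)$ and the value $R(x^+)$, for a step $\mu$ of our choice. Let $A$ be a known constant with $\norm{\nabla F(0)}+LD\le A$ and $|\Phi(x^\star)|\le AD$. The second condition only normalizes an additive constant.

\begin{corollary}\label{cor:composite}
Assume \textup{(H.1)--(H.3)}, and let $0<\eps\le1/4$ and $\mu=\eps D/(4A)$. Within the bounds \eqref{eq:bounds}, one can find $x$ such that, with probability at least $1-\eps$,
\[
\Phi\big(\prox_{\mu R}(x)\big)-\Phi(x^\star)\le\eps AD .
\]
\end{corollary}
\begin{proof}
Let $R_\mu(x)=R(x^+)+\norm{x-x^+}^2/(2\mu)$ be the Moreau envelope, and put $\Phi_\mu=F+R_\mu$. One call gives the value and the gradient of $\Phi_\mu$.

On $D\B$ we have $\norm{\nabla F}\le A$. Since $-\nabla F(x^\star)\in\partial R(x^\star)$,
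\[
\norm{\nabla R_\mu(x^\star)}\le A,\qquad0\le R(x^\star)-R_\mu(x^\star)\le\mu A^2/2 .
\]
Hence $\norm{\nabla\Phi_\mu}\le2A+2D/\mu\le10A/\eps$ on $D\B$. The function $f(y)=\eps\,\Phi_\mu(Dy)/(20AD)$ therefore satisfies the assumptions of Section~\ref{sec:min}. Theorem~\ref{thm:main}, with accuracy $\eps^2/40$, gives $x\in D\B$ with $\Phi_\mu(x)\le\Phi(x^\star)+\eps AD/2$.

Finally $L\le1/(2\mu)$, so the descent lemma and Young's inequality give
\[
F(x^+)\le F(x)+\mu A^2+\norm{x^+-x}^2/(2\mu).
\]
Thus $\Phi(x^+)\le\Phi_\mu(x)+\eps AD/4$.
\end{proof}

\section{Conclusions}

Quadratic memory is not needed to escape the polynomial rates of FISTA and of the subgradient method. About $n^{3/2}$ bits suffice for a quasi-polynomial number of oracle calls on every Lipschitz convex problem, because a preconditioner can be regenerated from the oracle instead of being stored. We leave three questions open: whether the memory can be reduced to nearly $n$, which is the memory of FISTA itself; whether the number of calls can be made polynomial; and whether randomization is necessary.

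\begin{thebibliography}{99}\small
\bibitem{BCLS26} C.~Bao, L.~Chen, J.~Li and D.~Sun. On the nonoccurrence of gradient restart in Nesterov accelerated gradient method. arXiv:2610.26546, 2026.
\bibitem{BT09} A.~Beck and M.~Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. \emph{SIAM J. Imaging Sci.}, 2:183--202, 2009.
\bibitem{Bla56} D.~Blackwell. An analog of the minimax theorem for vector payoffs. \emph{Pacific J. Math.}, 6:1--8, 1956.
\bibitem{Bla24} M.~Blanchard. Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. In \emph{FOCS}, 2024.
\bibitem{BZJ23a} M.~Blanchard, J.~Zhang and P.~Jaillet. Quadratic memory is necessary for optimal query complexity in convex optimization: center-of-mass is Pareto-optimal. In \emph{COLT}, 2023.
\bibitem{BZJ23b} M.~Blanchard, J.~Zhang and P.~Jaillet. Memory-constrained algorithms for convex optimization. In \emph{NeurIPS}, 2023.
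\bibitem{CP23} X.~Chen and B.~Peng. Memory-query tradeoffs for randomized convex optimization. In \emph{FOCS}, 2023.
\bibitem{Csa76} L.~Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.}, 5:618--623, 1976.
\bibitem{DHS11} J.~Duchi, E.~Hazan and Y.~Singer. Adaptive subgradient methods for online learning and stochastic optimization. \emph{J. Mach. Learn. Res.}, 12:2121--2159, 2011.
\bibitem{Gor88} Y.~Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, pages 84--106. Springer, 1988.
\bibitem{LLS} J.~Liang, T.~Luo and C.-B.~Sch\"onlieb. Improving ``fast iterative shrinkage-thresholding algorithm'': faster, smarter and greedier. arXiv:1811.01430, 2018.
\bibitem{Mac52} A.~M.~Macbeath. A theorem on non-homogeneous lattices. \emph{Ann. of Math.}, 56:269--293, 1952.
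\bibitem{MSSV22} A.~Marsden, V.~Sharan, A.~Sidford and G.~Valiant. Efficient convex optimization requires superlinear memory. In \emph{COLT}, 2022.
\bibitem{MBGM26} D.~Mart\'inez-Rubio, B.~Bullins, C.~Guzm\'an and M.~Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880, 2026.
\bibitem{NY83} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{Nes83} Y.~Nesterov. A method for solving the convex programming problem with convergence rate $O(1/k^2)$. \emph{Dokl. Akad. Nauk SSSR}, 269:543--547, 1983.
\bibitem{OC15} B.~O'Donoghue and E.~Cand\`es. Adaptive restart for accelerated gradient schemes. \emph{Found. Comput. Math.}, 15:715--732, 2015.
\bibitem{PT86} A.~Pajor and N.~Tomczak-Jaegermann. Subspaces of small codimension of finite-dimensional Banach spaces. \emph{Proc. Amer. Math. Soc.}, 97:637--642, 1986.
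\bibitem{Sip88} M.~Sipser. Expanders, randomness, or time versus space. \emph{J. Comput. System Sci.}, 36:379--383, 1988.
\bibitem{TW14} L.~N.~Trefethen and J.~A.~C.~Weideman. The exponentially convergent trapezoidal rule. \emph{SIAM Rev.}, 56:385--458, 2014.
\bibitem{Vai96} P.~M.~Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.}, 73:291--341, 1996.
\bibitem{WS19} B.~Woodworth and N.~Srebro. Open problem: the oracle complexity of convex optimization with limited memory. In \emph{COLT}, 2019.
\end{thebibliography}

\end{document}
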